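\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise,noabbrev,nameinlink]{cleveref}

\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\supp}{spt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
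\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Min--Max Duality for Diluted Ferromagnets]{Min--Max Duality for Diluted Ferromagnets: The Bethe Formula and the Potts Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cavity method predicts that the free energy of a ferromagnet on a sparse random graph is the largest value taken by the Bethe functional at a fixed point of belief propagation. On Erd\H{o}s--R\'enyi graphs this is a theorem for the Ising model. It has remained open for the Potts model and for multi-spin interactions, where several fixed points compete and the remainder in the interpolation method has no sign. A recent duality theorem for Gromov--Wasserstein distances overcomes a similar lack of convexity by writing an indefinite quadratic form as a min--max of linear terms. We adapt this idea and express the limiting free energy as the value of a two-player game whose payoff involves a single spin. From this we obtain the Bethe formula, at every temperature and every average degree, for ferromagnets of Ginibre type on Erd\H{o}s--R\'enyi graphs and hypergraphs. This class contains the Potts, clock, XY, and multi-spin models. As an application, we prove that the Potts model with at least three colors has a first-order transition on supercritical Erd\H{o}s--R\'enyi graphs and characterize the critical temperature.
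\end{abstract}
\maketitle

\section{Introduction}

The ferromagnetic Potts model is the standard example of a spin system in which ordered and disordered phases coexist. On a graph $G$ with vertex set $\{1,\dots,n\}$, its partition function with $q$ colors, inverse temperature $\beta\geq0$, and external field $b\geq 0$ is
\begin{equation}
\label{eq:PottsIntro}
Z_G(\beta,b)\coloneqq\sum_{\sigma\in\mathbb Z_q^n}\exp\Big(\beta\sum_{ij\in E(G)}\one\{\sigma_i=\sigma_j\}+b\sum_{i=1}^n\one\{\sigma_i=0\}\Big).
\end{equation}
When $G$ is sparse and random, the cavity method predicts the limit of $n^{-1}\log Z_G$. One solves a distributional recursion, known as belief propagation, evaluates the Bethe functional at each solution, and keeps the largest value \cite{DMS}.

A long-standing problem is to prove this prediction for the Erd\H{o}s--R\'enyi graph $G(n,t/n)$ when $q\geq3$. To our knowledge, even the existence of the limit at all temperatures has not been established. The same question for the Ising ferromagnet with multi-spin interactions on a random hypergraph is posed as an open problem in \cite{BCM}. Both standard approaches fail for these models. Local arguments cannot decide between competing solutions of the recursion. The interpolation method requires the effect of adding a random edge to be a convex or concave function of the distribution of one-spin marginals. For the Potts model, this function is an indefinite quadratic form.

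Rioux, Marks, Passeggeri, and Goldfeld \cite{RMPG} met an indefinite quadratic form in a different setting, the Gromov--Wasserstein (GW) problem. They linearize it with two auxiliary variables, one minimized and one maximized, and so reduce the GW problem to a family of optimal transport problems. We use the same idea to reduce a ferromagnet on a random graph to a family of one-spin problems. The resulting min--max formula equals both the limiting free energy and the Bethe prediction. This resolves the two problems above, and more generally proves the Bethe formula on Erd\H{o}s--R\'enyi graphs and hypergraphs for ferromagnets whose spins lie in a product of cyclic groups and circles. We then use the formula to show that the Potts transition on $G(n,t/n)$ is of first order whenever $q\geq3$ and $t>1$.

\subsection{Literature review}

Dembo and Montanari \cite{DM} proved the Bethe formula for the Ising model on locally tree-like graphs, using the uniqueness of the relevant fixed point in a positive field. Dembo, Montanari, and Sun \cite{DMS} studied general factor models. For the Potts model they obtained the limit in part of the parameter space and bounds elsewhere, leaving a gap in the regime of nonuniqueness. The gap has since been closed for \emph{regular} graphs: for even degrees in \cite{DMSS}, for random regular graphs in \cite{GSVY}, and for all locally tree-like regular graphs in \cite{BBC}, see also \cite{HJP}. In the regular case the Bethe prediction is a finite-dimensional optimization problem, whereas on $G(n,t/n)$ it ranges over distributions.

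Less is known for irregular graphs. Ruozzi \cite{Ruozzi12,Ruozzi13} showed that the Bethe partition function of a finite graph is a lower bound for log-supermodular models, for the Potts model, and for weight enumerators of linear codes. Can and van der Hofstad \cite{CH} reduced the Potts model on locally tree-like graphs to an Ising model whose fields may have both signs. A first-order transition on random graphs with light-tailed degrees was predicted in \cite{DGM}. The multi-spin ferromagnet was analyzed nonrigorously in \cite{FMRWZ}, and Barbier, Chan, and Macris \cite{BCM} proved that its multi-overlaps concentrate under a small perturbation.

The interpolation method for diluted systems \cite{FL,BGT} applies under convexity conditions of antiferromagnetic type, such as the condition POS of \cite{CKPZ}. The closest work without convexity is that of Dominguez and Mourrat \cite{DoMo1,DoMo2} on the stochastic block model. They enrich the model with Poisson external fields, prove a one-sided bound in terms of a Hamilton--Jacobi equation, and show that the limit, if it exists, is the value of a Bethe-type functional at some unspecified fixed point. We borrow their enrichment, and our upper bound parallels their fixed point representation. The main new step here is the matching lower bound.

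Finally, Theorem 1 in \cite{RMPG} rests on the identity
\begin{equation}
\label{eq:GWform}
\tfrac12x^{\intercal}\mathrm Mx=\inf_u\sup_v\left\{\tfrac12\|u\|^2-\tfrac12\|v\|^2+(\mathrm B_1^{\intercal}v-\mathrm B_0^{\intercal}u)^{\intercal}x\right\},\qquad \mathrm M=\mathrm B_1^{\intercal}\mathrm B_1-\mathrm B_0^{\intercal}\mathrm B_0,
\end{equation}
whose right-hand side involves $x$ only linearly. Min--max representations of this kind also appear in Bogolyubov's treatment of mean-field Hamiltonians \cite{Bog} and in the game representation of Hamilton--Jacobi equations \cite{ES}.

\section{Notation and Background}

We write $[n]=\{1,\dots,n\}$ and $\mu(f)=\int f\,d\mu$. The probability measures on a compact metric space $S$ are denoted by $\cP(S)$, the total mass of a finite measure $h$ by $|h|$, and all spaces of measures carry the weak topology. The Frobenius and operator norms of a matrix are $\|\cdot\|_{\mathrm F}$ and $\|\cdot\|_{\mathrm{op}}$.

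We use two standard facts about a Poisson process with finite intensity $\Lambda$, see Chapters 18 and 19 in \cite{LP}. Let $\Phi$ be a functional of the process and suppose that its increments $D_z\Phi$ under the addition of a point $z$ are bounded. Then
\begin{equation}
\label{eq:Poisson}
\Var_\Lambda(\Phi)\leq\int\EE_\Lambda[(D_z\Phi)^2]\,d\Lambda(z),\qquad \frac{d}{d\lambda}\EE_{\Lambda+\lambda\Lambda'}[\Phi]=\int\EE_{\Lambda+\lambda\Lambda'}[D_z\Phi]\,d\Lambda'(z).
\end{equation}
The second formula holds for finite signed $\Lambda'$ on any interval where $\Lambda+\lambda\Lambda'\geq0$.

\subsection{Ferromagnets}

Spins take values in a group $\Gamma$ which is a finite product of finite cyclic groups and circles. We write $0$ for its identity and $d\sigma$ for the Haar probability measure. For a finite set $V$, a function $f:\Gamma^V\to\RR$ is \emph{ferromagnetic} if $f=\sum_\chi a_\chi\re\chi$, where $\chi$ runs over the characters of $\Gamma^V$ and the coefficients $a_\chi\geq0$ are summable. Examples are the Potts interaction $\beta\one\{\sigma_1=\sigma_2\}$ on $\mathbb Z_q$, the multi-spin interaction $\beta\sigma_1\cdots\sigma_k$ on $\{\pm1\}\cong\mathbb Z_2$, and the interaction $\beta\cos(\sigma_1-\sigma_2)$ of the clock and XY models.

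For a ferromagnetic $H$, set $Z(H)=\int e^{H}d\sigma$ and let $\langle\cdot\rangle_H$ be the average under the Gibbs measure $e^Hd\sigma/Z(H)$. The following inequalities are due to Ginibre \cite{Ginibre}.

\begin{proposition}[Ginibre's inequalities]
\label{prop:Ginibre}
If $H,f,g$ are ferromagnetic, then $\langle f\rangle_H\geq0$ and $\langle fg\rangle_H\geq\langle f\rangle_H\langle g\rangle_H$.
\end{proposition}

The Gibbs measure is invariant under $\sigma\mapsto-\sigma$, so $\langle\chi\rangle_H$ is real and nonnegative for every character $\chi$. Integrating the second inequality in the coupling constants gives
\begin{equation}
\label{eq:supermodular}
\langle f\rangle_{H+g}\geq\langle f\rangle_H,\qquad Z(H+f+g)\,Z(H)\geq Z(H+f)\,Z(H+g).
\end{equation}

\subsection{The Diluted Model}

Fix $k\geq2$ and a ferromagnetic external field $B:\Gamma\to\RR$. Fix also a probability measure $\nu$ on $C(\Gamma^k)$ whose support is compact and consists of ferromagnetic functions, and let $K\geq1$ bound $\|J\|_\infty$ on $\supp(\nu)$.

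Given an average degree $t>0$, draw a Poisson number of edges with mean $tn/k$. Independently, each edge $e$ receives an interaction $J_e\sim\nu$ and independent uniform vertices $e_1,\dots,e_k\in[n]$. The partition function and free energy are
\[
Z_n\coloneqq\int_{\Gamma^n}\exp\Big(\sum_eJ_e(\sigma_{e_1},\dots,\sigma_{e_k})+\sum_{i=1}^nB(\sigma_i)\Big)d\sigma,\qquad F_n(t)\coloneqq\frac1n\EE\log Z_n .
\]
Symmetrizing $\nu$ under permutations of the $k$ arguments does not change the law of $Z_n$, so we take $\nu$ to be symmetric. By \eqref{eq:Poisson}, $\Var(\log Z_n)\leq K^2tn$. Any limit of $F_n(t)$ is thus also a limit in probability of $n^{-1}\log Z_n$.

\subsection{The Bethe Functional}

Given a ferromagnetic $H$ on $\Gamma^V$ and a root $o\in V$, let $\mu_{H,o}$ be the law of $\sigma_o$ under the Gibbs measure. The set of \emph{messages}, $\cM$, is the closure in $\cP(\Gamma)$ of all such laws, over all finite $V$. The set of \emph{fields}, $\cL\subset C(\Gamma)$, consists of the functions
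\[
\ell_{J,\mu_2,\dots,\mu_k}(\sigma_1)\coloneqq\int e^{J(\sigma_1,\dots,\sigma_k)}d\mu_2(\sigma_2)\cdots d\mu_k(\sigma_k),\qquad J\in\supp(\nu),\ \mu_2,\dots,\mu_k\in\cM .
\]
Both sets are compact. For $\ell_1,\dots,\ell_d\in\cL$, let $\BP(\ell_1,\dots,\ell_d)\in\cP(\Gamma)$ have density proportional to $e^B\ell_1\cdots\ell_d$. By \cref{lem:gluing} ahead, this is again a message, and $0\leq\log\mu(\ell)\leq K$ for all $\mu\in\cM$ and $\ell\in\cL$.

A \emph{state} is an element of $\cS\coloneqq\cP(\cM)$. Let $\cH$ be the set of finite nonnegative measures on $\cL$, and define the bilinear pairing
\[
[p,h]\coloneqq\iint\log\mu(\ell)\,dp(\mu)\,dh(\ell).
\]
For $p\in\cS$, take $J\sim\nu$ and $\mu_1,\dots,\mu_k\sim p$ independently, and set
\[
\xi(p)\coloneqq\frac1k\EE\log\int e^J\,d\mu_1\cdots d\mu_k,\qquad\nabla\xi(p)\coloneqq\mathrm{Law}(\ell_{J,\mu_2,\dots,\mu_k})\in\cP(\cL).
\]
Thus $\xi\geq 0$ measures the effect of adding an edge. For $h\in\cH$, let $\Pi$ be a Poisson process on $\cL$ with intensity $h$. The free energy and the state of a single spin exposed to the fields in $\Pi$ are
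\[
\psi(h)\coloneqq\EE\log\int_\Gamma e^{B(\sigma)}\prod_{\ell\in\Pi}\ell(\sigma)\,d\sigma,\qquad T(h)\coloneqq\mathrm{Law}(\BP(\Pi))\in\cS .
\]
The maps $\xi,\nabla\xi,\psi$, and $T$ are continuous. Along segments $p_\lambda=(1-\lambda)p+\lambda p'$ and $h_\lambda=(1-\lambda)h+\lambda h'$, the symmetry of $\nu$ and \eqref{eq:Poisson} give
\begin{equation}
\label{eq:derivatives}
\frac{d}{d\lambda}\xi(p_\lambda)=[p'-p,\nabla\xi(p_\lambda)],\qquad\frac d{d\lambda}\psi(h_\lambda)=[T(h_\lambda),h'-h].
\end{equation}
Moreover, $[p,\nabla\xi(p)]=k\xi(p)$.

For $t\geq0$ and $h\in\cH$, the belief propagation map and the Bethe functional are
\[
T_{t,h}(\pi)\coloneqq T\big(h+t\nabla\xi(\pi)\big),\qquad\cB_{t,h}(\pi)\coloneqq\psi\big(h+t\nabla\xi(\pi)\big)-t(k-1)\xi(\pi).
\]
The set $\Fix(t,h)\subset\cS$ of fixed points of $T_{t,h}$ is compact, and it is nonempty by \cref{prop:improvement} ahead. We put
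\[
\sM(t,h)\coloneqq\max_{\pi\in\Fix(t,h)}\cB_{t,h}(\pi).
\]
The Bethe prediction is that $F_n(t)\to\sM(t,0)$.

\section{The Variational Form}

We first trade the nonlinear functional $\xi$ for a min--max of affine ones. For $u,v\in\cS$, define
\begin{equation}
\label{eq:rkappa}
\begin{aligned}
r(u,v)&\coloneqq\int_0^1\nabla\xi\big(\lambda u+(1-\lambda)v\big)d\lambda\in\cP(\cL),\\
\kappa(u,v)&\coloneqq[u,r(u,v)]-\xi(u)=[v,r(u,v)]-\xi(v).
\end{aligned}
\end{equation}
The two expressions for $\kappa$ agree by \eqref{eq:derivatives}. Hence $[p,r(u,v)]-\kappa(u,v)$ equals $\xi(p)$ as soon as $u=p$ or $v=p$, and so
\begin{equation}
\label{eq:linearization}
\xi(p)=\max_{u\in\cS}\min_{v\in\cS}\big\{[p,r(u,v)]-\kappa(u,v)\big\}.
\end{equation}
The linear term $[p,r]$ is the effect of adding a random field with law $r$. In view of \eqref{eq:linearization}, we may try to remove the edges a few at a time and let two players choose the fields which replace them. Once all edges are gone, the spins are independent. With $N$ rounds and $\tau=t/N$, the value of this game is
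\begin{equation}
\label{eq:game}
\sV_N(t)\coloneqq\sup_{u_1\in\cS}\inf_{v_1\in\cS}\cdots\sup_{u_N\in\cS}\inf_{v_N\in\cS}\left\{\psi\Big(\tau\sum_{j=1}^Nr(u_j,v_j)\Big)-\tau\sum_{j=1}^N\kappa(u_j,v_j)\right\}.
\end{equation}

\begin{theorem}[Variational form and Bethe formula]
\label{thm:main}
For every $\Gamma,k,B,\nu$ as above and every $t>0$,
\[
\lim_{n\to\infty}F_n(t)=\lim_{N\to\infty}\sV_N(t)=\max_{\pi\in\Fix(t,0)}\cB_{t,0}(\pi).
\]
\end{theorem}

The proof gives a strategy to each player. By playing fixed points of belief propagation, the maximizer secures the Bethe value. By playing the law of the one-spin marginals of a finite system, the minimizer concedes no more than its free energy. The free energy is thus at least the Bethe value, and a cavity computation gives the reverse inequality. These steps are stated in \cref{sec:analysis} and combined in \cref{proof:thm:main}.

\begin{remark}[Comparison with the GW variational form]
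For $k=2$ we have $\xi(p)=\frac12Q(p,p)$ for a symmetric bilinear form $Q$, and the objective in \eqref{eq:linearization} is
\[
Q\big(p,\tfrac{u+v}2\big)-\tfrac12Q\big(\tfrac{u+v}2,\tfrac{u+v}2\big)+\tfrac12Q\big(\tfrac{u-v}2,\tfrac{u-v}2\big).
\]
As in \eqref{eq:GWform}, this is a linear term plus a difference of two quadratic terms in the auxiliary variables. The one-spin free energy $\psi$ takes the place that the optimal transport cost has in \cite{RMPG}.

Two changes are needed. First, the spectral decomposition used in \cite{RMPG} would produce signed measures on $\cL$, which cannot be realized by adding fields. The choice \eqref{eq:rkappa} always produces a probability measure. Second, the free energy is not given as an optimization problem over $p$, so there is no order of optimization to exchange by a minimax theorem. The $N$ small steps in \eqref{eq:game} replace that exchange.
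\end{remark}

\section{Analysis of the Game}
\label{sec:analysis}

Although $\xi$ need not be convex, it is convex in the directions obtained by strengthening ferromagnetic couplings. We establish this in \cref{sec:order} and then show that both players can restrict their attention to such directions.

\subsection{Convexity in Ordered Directions}
\label{sec:order}

For messages, write $\mu\preceq\mu'$ if $(\mu,\mu')$ is a limit of pairs $(\mu_{H,o},\mu_{H+f,o})$ with $H$ and $f$ ferromagnetic. For fields, write $\ell\preceq\ell'$ if $\ell=\ell_{J,\mu_2,\dots,\mu_k}$ and $\ell'=\ell_{J,\mu'_2,\dots,\mu'_k}$ with the same $J$ and with $\mu_j\preceq\mu_j'$ for each $j$. For two states, or two elements of $\cH$ of equal mass, the symbol $\preceq$ means that they are the marginals of a measure carried by ordered pairs. These relations are reflexive. We will not need them to be transitive.

\begin{lemma}[Gluing]
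\label{lem:gluing}
Let $\mu\preceq\mu'$ in $\cM$ and $\ell\preceq\ell'$ in $\cL$. Then:
\begin{enumerate}[leftmargin=*]
\item $0\leq\mu(\chi)\leq\mu'(\chi)$ for each character $\chi$ of $\Gamma$, and $1\leq\mu(\ell)\leq\mu'(\ell)\leq e^K$.
\item $\mu'(\ell')\,\mu(\ell)\geq\mu'(\ell)\,\mu(\ell')$.
\item If $d\leq d'$, $\ell'_1,\dots,\ell'_{d'}\in\cL$, and $\ell_j\preceq\ell_j'$ for $j\leq d$, then $\BP(\ell_1,\dots,\ell_d)\preceq\BP(\ell_1',\dots,\ell'_{d'})$. In particular, both are messages.
\end{enumerate}
\end{lemma}

The lemma follows by joining the underlying systems and applying \eqref{eq:supermodular}, see \cref{proof:lem:gluing}. Fix weights $\omega_\chi>0$, indexed by the characters of $\Gamma$ and summing to one. Then $\sd(\mu,\mu')\coloneqq\sum_\chi\omega_\chi|\mu(\chi)-\mu'(\chi)|\leq 1$ metrizes $\cM$. With $\sa(\mu)\coloneqq\sum_\chi\omega_\chi\mu(\chi)\in[0,1]$, item (1) gives
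\begin{equation}
\label{eq:metric}
\sd(\mu,\mu')=\sa(\mu')-\sa(\mu)\qquad\text{whenever }\mu\preceq\mu'.
\end{equation}

\begin{proposition}[Ordered convexity]
\label{prop:convexity}
Let $p\preceq p'$ in $\cS$, $g\preceq g'$ in $\cH$, and $h\in\cH$.
\begin{enumerate}[leftmargin=*]
\item $\nabla\xi(p)\preceq\nabla\xi(p')$ and $T(g)\preceq T(g'+h)$.
\item $\xi$ is convex on the segment from $p$ to $p'$, and $\psi$ is convex on the segments from $g$ to $g'$ and from $g$ to $g+h$.
\item If $p_1,\dots,p_L\in\cS$ satisfy $p_i\preceq p_j$ for all $i\leq j$, then $\xi\big(\frac1L\sum_{j}p_j\big)\leq\frac1L\sum_j\xi(p_j)$.
\end{enumerate}
\end{proposition}

The proof is in \cref{proof:prop:convexity}. Item (3) is our substitute for the convexity assumption of the interpolation method.

\subsection{The Maximizing Player}

A fixed point may disappear when $(t,h)$ is perturbed. The next result shows that an ordered perturbation always leaves another fixed point which is at least as good.

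\begin{proposition}[Monotone improvement]
\label{prop:improvement}
Let $\pi\in\cS$ and $\pi'=T_{t,h}(\pi)$. If $\pi\preceq\pi'$ or $\pi'\preceq\pi$, then
\begin{equation}
\label{eq:gain}
\cB_{t,h}(\pi')-\cB_{t,h}(\pi)\geq t\big(\xi(\pi')-\xi(\pi)-[\pi'-\pi,\nabla\xi(\pi)]\big)\geq0 .
\end{equation}
Moreover, the iterates of $T_{t,h}$ started from $\pi$ converge to a fixed point, and $\sM(t,h)\geq\cB_{t,h}(\pi)$. The hypothesis always holds for $\pi=T(0)$.
\end{proposition}

See \cref{proof:prop:improvement} for the proof. The monotonicity of a potential along ordered iterates is familiar from coding theory \cite{KYMP}.

\begin{proposition}[Strategy of the maximizer]
\label{prop:maximizer}
For all $N\geq1$, $\sV_N(t)\geq\sM(t,0)-Kt/\sqrt N$.
\end{proposition}

In each round the maximizer plays an optimal fixed point for a slightly shifted value of the remaining degree. The shift is chosen by a sup-convolution \cite{LL} and protects against jumps of the optimal fixed point, see \cref{proof:prop:maximizer}.

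\subsection{The Minimizing Player}
\label{sec:minimizer}

We enrich the diluted model with fields and pins. Given $s\geq0$, $h\in\cH$, and an integer $0\leq\theta<n$, draw the edges with average degree $s$. At each vertex $i$, multiply the weight by $\prod_{\ell\in\Pi_i}\ell(\sigma_i)$, where the $\Pi_i$ are independent Poisson processes with intensity $h$. Finally, \emph{pin} the vertices $1,\dots,\theta$, that is, integrate their spins against $\delta_0$ in place of $d\sigma$.

Let $F_{n,\theta}(s,h)$ be the resulting free energy, so that $F_{n,0}(t,0)=F_n(t)$ and $F_{n,0}(0,h)=\psi(h)$. Setting $\theta$ spins to $0$ affects only the terms which involve them. Thus, for $s+|h|\leq t$,
\begin{equation}
\label{eq:pincost}
|F_{n,\theta}(s,h)-F_{n,0}(s,h)|\leq C_0\theta/n,\qquad C_0\coloneqq2\|B\|_\infty+2Kt .
\end{equation}
Write $\langle\cdot\rangle$ for the Gibbs average and $\mu_i$ for the marginal of $\sigma_i$, which is random through the edges and fields. Let $p_{n,\theta}(s,h)$ be the law of $\mu_i$ for a uniformly chosen $i\in[n]$.

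\begin{lemma}[Pinning]
\label{lem:pinning}
Consider a finite system with a ferromagnetic Hamiltonian, finitely many fields from $\cL$, and some pinned vertices.
\begin{enumerate}[leftmargin=*]
\item Its Gibbs measure is invariant under $\sigma\mapsto-\sigma$ and satisfies the inequalities of \cref{prop:Ginibre}. Its one-spin marginals lie in $\cM$.
\item Adding ferromagnetic terms or pins replaces each marginal $\mu_i$ by some $\mu_i'\succeq\mu_i$.
\item Suppose that we add ferromagnetic terms involving only a set $R$ of vertices and possibly some new vertices. Then $\sd(\mu_i,\mu_i')\leq\sa(\mu_i^R)-\sa(\mu_i)$, where $\mu^R_i$ is the marginal in the original system with $R$ pinned as well.
\end{enumerate}
\end{lemma}

This is proved in \cref{proof:lem:pinning}. By item (2), $p_{n,\theta}\preceq p_{n,\theta'}$ for $\theta\leq\theta'$, and $A_{n,\theta}\coloneqq\EE\,\sa(\mu_n)\in[0,1]$ is nondecreasing in $\theta$. Here and below we omit $(s,h)$ when no confusion can arise. Put $w_n=\lceil n^{3/4}\rceil$ and $\Delta_{n,\theta}\coloneqq A_{n,\theta+w_n}-A_{n,\theta}$. By telescoping,
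\begin{equation}
\label{eq:averageDelta}
\frac1\Theta\sum_{\theta=0}^{\Theta-1}\Delta_{n,\theta}\leq\frac{w_n}\Theta\qquad\text{whenever }\Theta+w_n\leq n .
\end{equation}
In the setting of item (3), let $R\subset[n]$ be deterministic. Since the vertices are exchangeable,
\begin{equation}
\label{eq:stability}
\EE\,\sd(\mu_i,\mu_i')\leq\Delta_{n,\theta}\qquad\text{if }|R|\leq w_n\text{ and }i\notin R\cup[\theta].
\end{equation}

We call a sequence of parameters $(n,\theta,s,h)$ with $n\to\infty$ \emph{regular with limit $p$} if $s+|h|$ is bounded, $\theta=o(n)$, $\Delta_{n,\theta}(s,h)\to0$, and $p_{n,\theta}(s,h)\to p$.

\begin{proposition}[Replica symmetry]
\label{prop:RS}
Consider a regular sequence with limit $p$. Fix $j\geq1$ and let $i_1,\dots,i_j$ be independent uniform vertices. Then the Gibbs marginal of $(\sigma_{i_1},\dots,\sigma_{i_j})$, viewed as a random element of $\cP(\Gamma^j)$, converges in distribution to $\rho_1\otimes\cdots\otimes\rho_j$, where $\rho_1,\dots,\rho_j$ are independent with law $p$.
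\end{proposition}

For Ising spins this is close to the main result of \cite{BCM}, and pinning serves the same purpose in inference problems \cite{Montanari,CKPZ}. For general $\Gamma$, Ginibre's second inequality controls only the real parts of characters. The proof in \cref{proof:prop:RS} handles the imaginary parts by a separate positivity argument.

\begin{proposition}[Strategy of the minimizer]
\label{prop:minimizer}
We have that
\[
\limsup_{N\to\infty}\sV_N(t)\leq\liminf_{n\to\infty}F_n(t).
\]
\end{proposition}

The minimizer plays the average of the states $p_{n,\theta}$ over $\theta$, a choice in the spirit of adaptive interpolation \cite{BM}. Near a first-order transition this average can be a mixture of different phases. The states in the mixture are ordered, however, so \cref{prop:convexity} gives the resulting error the right sign. See \cref{proof:prop:minimizer} for details.

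\subsection{The Cavity Bound}

\begin{proposition}[Upper bound]
\label{prop:cavity}
There is a regular sequence with $h=0$ whose limit $p$ lies in $\Fix(t,0)$ and satisfies $\limsup_{n\to\infty}F_n(t)\leq\cB_{t,0}(p)$.
\end{proposition}

The proof, in \cref{proof:prop:cavity}, combines \cref{prop:RS} with the scheme of Aizenman, Sims, and Starr \cite{ASS}.

\section{The Potts and Multi-Spin Ferromagnets}

For the two models discussed in the introduction, a message is described by one number. In the Potts model, $x\in[0,1]$ stands for the message $x\delta_0+(1-x)\mathrm{Unif}(\mathbb Z_q)$. Define
\[
\gamma\coloneqq\frac{e^\beta-1}{e^\beta+q-1},\qquad x_b\coloneqq\frac{e^b-1}{e^b+q-1},\qquad x\oplus y\coloneqq\frac{x+y+(q-2)xy}{1+(q-1)xy}.
\]
The operation $\oplus$ corresponds to the normalized product of messages. It is associative, commutative, and nondecreasing on $[0,1]$. Given $\pi\in\cP([0,1])$, let $x_1,x_2,\dots$ be independent with law $\pi$ and let $D$ be an independent Poisson variable with mean $t$. The belief propagation map and the Bethe functional become
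\begin{equation}
\label{eq:PottsBP}
\pi\longmapsto\mathrm{Law}\big(x_b\oplus\gamma x_1\oplus\cdots\oplus\gamma x_D\big)
\end{equation}
and
\[
\begin{aligned}
\cB^{\mathrm P}_{\beta,b}(\pi)\coloneqq{}&\frac t2\log\Big(1+\frac{e^\beta-1}q\Big)-\frac t2\EE\log\big(1+(q-1)\gamma x_1x_2\big)\\
&+\EE\log\Big(e^b\prod_{i=1}^D\big(1+(q-1)\gamma x_i\big)+(q-1)\prod_{i=1}^D(1-\gamma x_i)\Big).
\end{aligned}
\]

\begin{corollary}[Potts free energy]
\label{cor:Potts}
Let $q\geq2$, $t>0$, $\beta,b\geq0$, and $G\sim G(n,t/n)$. Then $n^{-1}\log Z_G(\beta,b)$ converges in probability and in mean to
\[
\varphi(\beta,b)\coloneqq\max\big\{\cB^{\mathrm P}_{\beta,b}(\pi):\pi\in\cP([0,1])\text{ is a fixed point of \eqref{eq:PottsBP}}\big\}.
\]
\end{corollary}

In the multi-spin model, $x\in[0,1]$ stands for the mean of a $\pm1$ spin. With $D$ and $x_1,x_2,\dots$ as above, let $y_1,y_2,\dots$ be independent copies of $\tanh(\beta)\,x_1\cdots x_{k-1}$, independent of $D$.

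\begin{corollary}[Multi-spin free energy]
\label{cor:kspin}
Let $\Gamma=\{\pm1\}$, $J=\beta\sigma_1\cdots\sigma_k$, and $B(\sigma)=b\sigma$ with $\beta,b\geq0$. Then $F_n(t)+\log2$ converges to the maximum of
\[
\begin{aligned}
\frac tk\log\cosh\beta&+\EE\log\Big(e^b\prod_{i=1}^D(1+y_i)+e^{-b}\prod_{i=1}^D(1-y_i)\Big)\\
&-\frac{t(k-1)}k\EE\log\big(1+\tanh(\beta)\,x_1\cdots x_k\big)
\end{aligned}
\]
over all $\pi\in\cP([0,1])$ for which $\tanh\big(b+\sum_{i=1}^D\artanh y_i\big)$ has law $\pi$.
\end{corollary}

Both corollaries are specializations of \cref{thm:main}, see \cref{proof:corollaries}.

We return to the Potts model and take $b=0$. The point mass at $x=0$ is then a fixed point. It describes the disordered phase, and its Bethe value is
\[
\varphi_0(\beta)\coloneqq\log q+\frac t2\log\Big(1+\frac{e^\beta-1}q\Big).
\]
The linearization of \eqref{eq:PottsBP} at this point multiplies the mean by $t\gamma$. The next result shows that an ordered phase takes over strictly before $t\gamma$ reaches $1$, and that the energy jumps when it does.

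\begin{theorem}[First-order transition]
\label{thm:firstOrder}
Let $q\geq3$ and $t>1$. Let $\beta_c$ be the infimum of the $\beta\geq0$ for which \eqref{eq:PottsBP}, with $b=0$, has a fixed point $\pi$ with $\cB^{\mathrm P}_{\beta,0}(\pi)>\varphi_0(\beta)$. Then
\[
0<\beta_c<\log\Big(1+\frac q{t-1}\Big).
\]
Moreover, $\varphi(\beta,0)=\varphi_0(\beta)$ for $\beta\leq\beta_c$, and $\varphi(\cdot,0)$ is not differentiable at $\beta_c$.
\end{theorem}

To prove this, we iterate \eqref{eq:PottsBP} at $t\gamma=1$ in a small field. For $q\geq3$ the iterates escape from the disordered state, and \eqref{eq:gain} yields a gain that does not vanish with the field. See \cref{proof:thm:firstOrder}.

\section{Proofs of Main Results}

\subsection{Proof of \texorpdfstring{\cref{thm:main}}{Theorem 1}}
\label{proof:thm:main}
\cref{prop:maximizer,prop:minimizer,prop:cavity}, which are proved below, give
\[
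\limsup_{n\to\infty}F_n(t)\leq\sM(t,0)\leq\liminf_{N\to\infty}\sV_N(t)\leq\limsup_{N\to\infty}\sV_N(t)\leq\liminf_{n\to\infty}F_n(t).
\]
All of these quantities are therefore equal.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:convexity}}{Proposition 2}}
\label{proof:prop:convexity}
For the first claim in (1), use the same $J$ on both sides and $k-1$ independent ordered pairs of messages. For the second, take a Poisson process of ordered pairs $(\ell,\ell')$ whose intensity has marginals $g$ and $g'$, and an independent Poisson process with intensity $h$. Then apply \cref{lem:gluing} (3).

For (2), take logarithms in \cref{lem:gluing} (1) and (2) and integrate against the ordered couplings. For any $p\preceq p'$, $g\preceq g'$, and $h\in\cH$, this yields
\begin{equation}
\label{eq:copositive}
[p'-p,h]\geq0,\qquad[p'-p,g'-g]\geq0 .
\end{equation}
Let $p_\lambda$ and $g_\lambda$ denote the segments from $p$ to $p'$ and from $g$ to $g'$. Mixing the ordered couplings with diagonal ones shows that $p_\lambda\preceq p_{\lambda'}$ and $g_\lambda\preceq g_{\lambda'}$ for $\lambda\leq\lambda'$. By \eqref{eq:derivatives}, the derivatives of the three functions in (2) are
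\[
[p'-p,\nabla\xi(p_\lambda)],\qquad[T(g_\lambda),g'-g],\qquad[T(g+\lambda h),h].
\]
Each is nondecreasing in $\lambda$ by (1) and \eqref{eq:copositive}.

For (3), let $\bar p_j$ be the average of $p_1,\dots,p_j$. Averaging couplings gives $\bar p_j\preceq p_{j+1}$. By (2), $(j+1)\xi(\bar p_{j+1})\leq j\xi(\bar p_j)+\xi(p_{j+1})$, and the claim follows by induction.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:improvement}}{Proposition 3}}
\label{proof:prop:improvement}
Put $g=h+t\nabla\xi(\pi)$ and $g'=h+t\nabla\xi(\pi')$, so that $T(g)=\pi'$. By \cref{prop:convexity}, $g$ and $g'$ are ordered in one direction or the other, and $\psi$ is convex between them. Hence
\[
\psi(g')-\psi(g)\geq[\pi',g'-g]=tk\xi(\pi')-t[\pi',\nabla\xi(\pi)].
\]
Subtract $t(k-1)(\xi(\pi')-\xi(\pi))$ from both sides and use $[\pi,\nabla\xi(\pi)]=k\xi(\pi)$. This gives the first inequality in \eqref{eq:gain}. The second holds because $\xi$ is convex between $\pi$ and $\pi'$.

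By \cref{prop:convexity} (1), $T_{t,h}$ preserves $\preceq$. Thus consecutive iterates $\pi_j,\pi_{j+1}$ are always ordered in the same direction, and $\cB_{t,h}(\pi_j)$ is nondecreasing. By \eqref{eq:metric}, the sequence $\pi_j(\sa)$ is monotone in $[0,1]$, and the $1$-Wasserstein distance between $\pi_j$ and $\pi_{j+1}$ with respect to $\sd$ is at most $|\pi_{j+1}(\sa)-\pi_j(\sa)|$. These distances are summable, so the iterates converge. By continuity, the limit is a fixed point whose Bethe value is at least $\cB_{t,h}(\pi)$. The last assertion is \cref{prop:convexity} (1) with $g=g'=0$.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:maximizer}}{Proposition 4}}
\label{proof:prop:maximizer}
We write the game recursively. With $\tau=t/N$, set
\begin{equation}
\label{eq:recursion}
W_0=\psi,\qquad W_{j+1}(h)=\sup_{u\in\cS}\inf_{v\in\cS}\big\{W_j(h+\tau r(u,v))-\tau\kappa(u,v)\big\},
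\end{equation}
so that $\sV_N(t)=W_N(0)$.

Suppose that $\pi\in\Fix(s',h)$ attains $\sM(s',h)$, and let $r\in\cP(\cL)$ and $0\leq\lambda\leq s'$. By \cref{prop:convexity} (1), $\pi\preceq T_{s',h+\tau r}(\pi)$ and $T_{s'-\lambda,h}(\pi)\preceq\pi$. We apply \cref{prop:improvement} and then bound $\psi$ from below by its tangent at $h+s'\nabla\xi(\pi)$, as permitted by \cref{prop:convexity} (2). This gives
\begin{align}
\sM(s',h+\tau r)&\geq\cB_{s',h+\tau r}(\pi)\geq\sM(s',h)+\tau[\pi,r],\label{eq:addField}\\
\sM(s'-\lambda,h)&\geq\cB_{s'-\lambda,h}(\pi)\geq\sM(s',h)-\lambda\xi(\pi).\label{eq:removeEdges}
\end{align}

For $\epsilon>0$ and $s\geq0$, define
\[
\sM_\epsilon(s,h)\coloneqq\sup_{s'\geq0}\left\{\sM(s',h)-\frac{(s'-s)^2}{2\epsilon}\right\}\geq\sM(s,h).
\]
Since $\xi\geq0$ and $\log\mu(\ell)\leq K$, we have $\sM(s',h)\leq\psi(h)+Ks'$. In particular,
\begin{equation}
\label{eq:terminal}
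\sM_\epsilon(0,h)\leq\psi(h)+K^2\epsilon/2 .
\end{equation}
The same bound confines the supremum to a bounded range of $s'$. The set of pairs $(s',\pi)$ with $\pi\in\Fix(s',h)$ is closed, and $\cB_{s',h}(\pi)$ is continuous on it. The supremum is therefore attained at some $s'$, with some $\pi$ attaining $\sM(s',h)$.

We claim that $(s'-s)/\epsilon\leq\xi(\pi)$. If $s'=0$, this holds because $\xi\geq0$. If $s'>0$, compare $s'$ with $s'-\lambda$ and use \eqref{eq:removeEdges} to get
\[
-\lambda\xi(\pi)+\frac{2\lambda(s'-s)-\lambda^2}{2\epsilon}\leq0 .
\]
Dividing by $\lambda$ and letting $\lambda\downarrow0$ proves the claim.

Now let $s\geq\tau$, let $v\in\cS$ be arbitrary, and put $r=r(\pi,v)$. Keeping the same $s'$ and using \eqref{eq:addField}, the claim, and \eqref{eq:rkappa},
\[
\begin{aligned}
\sM_\epsilon(s-\tau,h+\tau r)&\geq\sM(s',h)+\tau[\pi,r]-\frac{(s'-s+\tau)^2}{2\epsilon}\\
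&=\sM_\epsilon(s,h)+\tau[\pi,r]-\tau\frac{s'-s}\epsilon-\frac{\tau^2}{2\epsilon}\\
&\geq\sM_\epsilon(s,h)+\tau\kappa(\pi,v)-\frac{\tau^2}{2\epsilon}.
\end{aligned}
\]
Take $s=(j+1)\tau$ and $u=\pi$ in \eqref{eq:recursion}. Starting from \eqref{eq:terminal}, induction on $j$ gives
\[
W_j(h)\geq\sM_\epsilon(j\tau,h)-\frac{K^2\epsilon}2-\frac{j\tau^2}{2\epsilon}\qquad\text{for all }h\in\cH .
\]
The result follows with $j=N$, $h=0$, and $\epsilon=t/(K\sqrt N)$.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:RS}}{Proposition 5}}
\label{proof:prop:RS}
Throughout, $i_1,i_2,\dots$ are independent uniform vertices and $\Cov$ is the covariance under the Gibbs measure. Call a continuous $f:\Gamma\to\RR$ \emph{decorrelated} if $\EE\big[\Cov(f(\sigma_{i_1}),f(\sigma_{i_2}))^2\big]\to0$.

Let $\mathrm C$ be the covariance matrix of $(f(\sigma_i))_{i\in[n]}$. For any real observable $\Psi$ with $|\Psi|\leq1$, the Cauchy--Schwarz inequality gives
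\[
\frac1n\sum_{i=1}^n\Cov(\Psi,f(\sigma_i))^2\leq\frac1n\|\mathrm C\|_{\mathrm{op}}\leq\frac1n\|\mathrm C\|_{\mathrm F}.
\]
Consequently, if $f$ is decorrelated and $\Psi$ is a uniformly bounded observable which may depend on the sampled vertices other than $i_l$, then
\begin{equation}
\label{eq:peel}
\EE\big|\langle\Psi f(\sigma_{i_l})\rangle-\langle\Psi\rangle\langle f(\sigma_{i_l})\rangle\big|\to0 .
\end{equation}

\smallskip
\emph{Step 1: real parts of characters are decorrelated.} Let $f=\re\chi$ and fix distinct $i,i'>\theta$. Add the ferromagnetic term $\lambda f(\sigma_{i'})$ to the Hamiltonian, where $\lambda>0$. The second derivative of $\langle f(\sigma_i)\rangle$ in $\lambda$ is a third cumulant and is at most $8$ in absolute value. Thus $\langle f(\sigma_i)\rangle$ increases by at least $\lambda\Cov(f(\sigma_i),f(\sigma_{i'}))-4\lambda^2$. By \eqref{eq:stability}, the expected increase is at most $\Delta_{n,\theta}/\omega_\chi$, so
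\[
\EE\Cov(f(\sigma_i),f(\sigma_{i'}))\leq\frac{\Delta_{n,\theta}}{\lambda\omega_\chi}+4\lambda .
\]
The covariance lies in $[0,1]$ by \cref{lem:pinning} (1). The vertices $i_1,i_2$ are distinct and unpinned with probability tending to one. Letting $n\to\infty$ and then $\lambda\downarrow0$ shows that $f$ is decorrelated.

\smallskip
\emph{Step 2: imaginary parts of characters are decorrelated.} Fix $\chi$ and $L\geq2$. For $l\in[L]$, put $X_l=\re\chi(\sigma_{i_l})$ and $Y_l=\im\chi(\sigma_{i_l})$. By \cref{lem:pinning} (1), $\langle Y_l\rangle=0$ and $c_l\coloneqq1+\langle X_l\rangle\in[1,2]$. For signs $\varepsilon\in\{\pm1\}^L$, define
\[
P(\varepsilon)\coloneqq\Big\langle\prod_{l=1}^L\big(1+X_l+\sqrt{-1}\,\varepsilon_lY_l\big)\Big\rangle=\Big\langle\prod_{l=1}^L\big(1+\chi(\sigma_{i_l})^{\varepsilon_l}\big)\Big\rangle .
\]
This is a sum of Gibbs averages of characters, so $P(\varepsilon)\geq0$. For $z\in\RR^L$, averaging $P(\varepsilon)(\sum_lz_l\varepsilon_l)^2$ over all signs gives
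\[
\sum_{l\neq l'}z_lz_{l'}\Big\langle Y_lY_{l'}\prod_{l''\neq l,l'}(1+X_{l''})\Big\rangle\leq\|z\|^2\Big\langle\prod_{l=1}^L(1+X_l)\Big\rangle .
\]
By Step 1 and \eqref{eq:peel}, the factors $1+X_l$ can be taken out of the brackets one at a time. Divide by $\prod_lc_l\geq1$ and substitute $z_l=c_ly_l$. We obtain, simultaneously for all $y\in\RR^L$,
\[
\sum_{l\neq l'}y_ly_{l'}\langle Y_lY_{l'}\rangle\leq(4+\delta_n)\|y\|^2,
\]
where $\delta_n\geq0$ is random and $\EE\delta_n\to0$. The matrix $(\langle Y_lY_{l'}\rangle)_{l,l'\in[L]}$ is positive semidefinite, has trace at most $L$, and has largest eigenvalue at most $5+\delta_n$. Its squared Frobenius norm is thus at most $(5+\delta_n)L$. By symmetry among the indices, $\limsup_n\EE[\langle Y_1Y_2\rangle^2]\leq5/(L-1)$. As $L$ is arbitrary, $\im\chi$ is decorrelated.

Together with \eqref{eq:peel}, Steps 1 and 2 show that, for all characters $\chi_1,\dots,\chi_j$ of $\Gamma$,
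\begin{equation}
\label{eq:factorization}
\EE\Big|\Big\langle\prod_{l=1}^j\chi_l(\sigma_{i_l})\Big\rangle-\prod_{l=1}^j\mu_{i_l}(\chi_l)\Big|\to0 .
\end{equation}

\smallskip
\emph{Step 3: the empirical law $\hat p_n=\frac1n\sum_i\delta_{\mu_i}$ converges in probability to $p$.} Let $f=\sum_\chi a_\chi\re\chi$ be a finite sum with $a_\chi\geq0$, and put $\phi(\mu)=\log\mu(e^f)$. Add the terms $f(\sigma_{\theta+1}),\dots,f(\sigma_{\theta+w_n})$ to the Hamiltonian one after another. The logarithm of the partition function increases by
\[
U=\sum_{l=1}^{w_n}\phi\big(\mu^{(l-1)}_{\theta+l}\big),
\]
where $\mu^{(l-1)}$ denotes the marginals after $l-1$ additions. By \eqref{eq:stability} and the uniform continuity of $\phi$,
\[
\EE\Big|\frac U{w_n}-\frac1{w_n}\sum_{l=1}^{w_n}\phi(\mu_{\theta+l})\Big|\to0 .
\]
On the other hand, $U$ is a difference of two log-partition functions, each of variance $O(n)$ by \eqref{eq:Poisson}. Hence $\Var(U/w_n)=O(n^{-1/2})$. As $\phi$ is bounded, the variance of $w_n^{-1}\sum_l\phi(\mu_{\theta+l})$ tends to zero. The variables $\phi(\mu_i)$ with $i>\theta$ are exchangeable, so any two of them are asymptotically uncorrelated. Since $\theta=o(n)$ and $\EE\hat p_n=p_{n,\theta}\to p$, we conclude that $\hat p_n(\phi)\to p(\phi)$ in probability.

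Let $\hat p$ be a subsequential limit in distribution of $\hat p_n$ in the compact space $\cS$. Almost surely,
\begin{equation}
\label{eq:identify}
\int\log\mu(e^f)\,d\hat p(\mu)=\int\log\mu(e^f)\,dp(\mu)
\end{equation}
for all $f$ as above, first with rational coefficients and then by continuity. Both sides are real analytic in any finite set of coefficients, because $\re\mu(e^f)$ is locally bounded away from zero, uniformly in $\mu$, on the complex strip $\sum_\chi|\im a_\chi|<1$. So \eqref{eq:identify} holds for coefficients of arbitrary sign, and by density for every even continuous $f$.

Take $f=\log(1+\lambda g)$ with $g$ even and continuous, and expand in small $\lambda$. It follows that $\mu(g)$ has the same moments, and hence the same law, under $\hat p$ and $p$. Every message is invariant under $\sigma\mapsto-\sigma$, so this extends to all continuous $g$. By the Cram\'er--Wold theorem, $\hat p=p$.

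\smallskip
By Step 3, $(\mu_{i_1},\dots,\mu_{i_j})$ converges in distribution to $(\rho_1,\dots,\rho_j)$. The Fourier coefficients generate the weak topology of $\cP(\Gamma^j)$, so \eqref{eq:factorization} completes the proof.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:minimizer}}{Proposition 6}}
\label{proof:prop:minimizer}
Let $n$ be large, let $\Theta=\lceil n^{7/8}\rceil$, and consider parameters with $s+|h|\leq t$. With $J\sim\nu$ and independent uniform vertices $i_1,\dots,i_k$, define
\[
e_{n,\theta}(s,h)\coloneqq\frac1k\EE\log\big\langle e^{J(\sigma_{i_1},\dots,\sigma_{i_k})}\big\rangle\in[0,K].
\]
Let $\bar F_n$, $\bar p_n$, and $\bar e_n$ be the averages of $F_{n,\theta}$, $p_{n,\theta}$, and $e_{n,\theta}$ over $0\leq\theta<\Theta$. We claim that
\[
\eta_n\coloneqq\sup_{s+|h|\leq t}\ \frac1\Theta\sum_{\theta=0}^{\Theta-1}\big|e_{n,\theta}(s,h)-\xi(p_{n,\theta}(s,h))\big|\to0 .
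\]
Suppose not. The summands are bounded and $w_n/\Theta\to0$. By \eqref{eq:averageDelta} and Markov's inequality, we can then find parameters $(n,\theta,s,h)$ with $n\to\infty$, $\theta<\Theta$, and $\Delta_{n,\theta}\to0$, along which the summand stays bounded away from zero. By compactness of $\cS$, a subsequence is regular with some limit $p$. Along it, $e_{n,\theta}\to\xi(p)$ by \cref{prop:RS} and $\xi(p_{n,\theta})\to\xi(p)$ by continuity. This is a contradiction.

Since $p_{n,\theta}\preceq p_{n,\theta'}$ for $\theta\leq\theta'$, \cref{prop:convexity} (3) now gives
\begin{equation}
\label{eq:supersolution}
\bar e_n(s,h)\geq\xi(\bar p_n(s,h))-\eta_n .
\end{equation}

Let $\tau=t/N\leq s$ and $r\in\cP(\cL)$. By \eqref{eq:Poisson}, the derivative of $\lambda\mapsto\bar F_n(s-\lambda,h+\lambda r)$ is $[\bar p_n,r]-\bar e_n$, evaluated at $(s-\lambda,h+\lambda r)$. For $\lambda\leq\tau$, the system with these parameters can be coupled to agree with the system at $(s,h)$ with probability at least $1-2n\tau$. The derivative therefore differs from its value at $\lambda=0$ by at most $4Kn\tau$.

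Take $v=\bar p_n(s,h)$, any $u\in\cS$, and $r=r(u,v)$. By \eqref{eq:supersolution} and \eqref{eq:rkappa},
\[
\begin{aligned}
\bar F_n(s-\tau,h+\tau r)&\leq\bar F_n(s,h)+\tau\big([v,r]-\xi(v)+\eta_n\big)+4Kn\tau^2\\
&=\bar F_n(s,h)+\tau\kappa(u,v)+\tau\eta_n+4Kn\tau^2 .
\end{aligned}
\]
We use this choice of $v$, with $s=(j+1)\tau$, in \eqref{eq:recursion}. By \eqref{eq:pincost}, $W_0(h)\leq\bar F_n(0,h)+C_0\Theta/n$. Induction on $j$ then gives, for $|h|\leq t-j\tau$,
\[
W_j(h)\leq\bar F_n(j\tau,h)+\frac{C_0\Theta}n+j\big(\tau\eta_n+4Kn\tau^2\big).
\]
With $j=N$, $h=0$, and one more application of \eqref{eq:pincost},
\[
\sV_N(t)\leq F_n(t)+\frac{2C_0\Theta}n+t\eta_n+\frac{4Knt^2}N .
\]
The left-hand side does not depend on $n$. We may thus let $N\to\infty$ first and $n\to\infty$ afterwards.
\qed

\subsection{Proof of \texorpdfstring{\cref{prop:cavity}}{Proposition 7}}
\label{proof:prop:cavity}
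Throughout, $h=0$. Put $t_n=t(n/(n+1))^{k-1}$, and call the system with parameters $(n,\theta,t_n,0)$ the \emph{base system}. The systems of average degree $t$ on $n$ and on $n+1$ vertices are obtained from it as follows.
\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item For $n$ vertices, add a Poisson number of uniform edges with mean $n(t-t_n)/k$. This mean tends to $t(k-1)/k$.
\item For $n+1$ vertices, add the new vertex and a Poisson number of edges containing it, with mean $\frac{t(n+1)}k\big(1-(\frac n{n+1})^k\big)$. This mean tends to $t$. With probability tending to one, each of these edges contains the new vertex exactly once. Its other vertices are then independent and uniform in $[n]$. As $\nu$ is symmetric, we may place the new vertex first.
\end{enumerate}
In particular, the increments $I_{n,\theta}\coloneqq(n+1)F_{n+1,\theta}(t,0)-nF_{n,\theta}(t,0)$ are uniformly bounded.

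Let $\bar n\to\infty$ along a sequence on which $F_{\bar n}(t)$ tends to $\limsup_nF_n(t)$. Choose $(n,\theta)$ uniformly among the pairs of integers with $\bar n^{9/10}\leq n<\bar n$ and $0\leq\theta<\bar n^{4/5}$. By telescoping and \eqref{eq:pincost}, the mean of $I_{n,\theta}$ is $F_{\bar n}(t)+o(1)$. By \eqref{eq:averageDelta}, the mean of $\Delta_{n,\theta}(t_n,0)$ is $O(\bar n^{-1/20})$. Markov's inequality and the boundedness of the increments then provide a pair $(n,\theta)$ with
\[
I_{n,\theta}\geq F_{\bar n}(t)-o(1),\qquad\Delta_{n,\theta}(t_n,0)=o(1).
\]
After passing to a subsequence, the corresponding base systems form a regular sequence with some limit $p$.

In (a) and (b), condition on the number of added edges and on their interactions. The change in the log-partition function is then a continuous function of the joint Gibbs marginal, in the base system, of finitely many uniform vertices. Its absolute value is at most $\|B\|_\infty$ plus $K$ times the number of added edges. By \cref{prop:RS} and dominated convergence, the expected change tends to $t(k-1)\xi(p)$ in (a) and to $\psi(t\nabla\xi(p))$ in (b). Hence $I_{n,\theta}\to\cB_{t,0}(p)$, which gives the claimed bound.

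It remains to show that $p$ is a fixed point. Write $\mu_i$ for the marginals in the base system and $\mu_i'$ for those in (b). By \cref{prop:RS} again, the law of $\mu'_{n+1}$ converges to $T(t\nabla\xi(p))$. By exchangeability, $\mu'_{n+1}$ has the same law as $\mu'_n$. Let $R\subset[n]$ be the set of neighbors of the new vertex, which is independent of the base system. By \eqref{eq:stability},
\[
\EE\,\sd(\mu_n,\mu_n')\leq\Delta_{n,\theta}(t_n,0)+\mathbb P(n\in R)+\mathbb P(|R|>w_n)\to0 .
\]
Since $\theta=o(n)$, the law of $\mu_n$ converges to $p$. Therefore $p=T(t\nabla\xi(p))$.
\qed

\subsection{Proof of \texorpdfstring{\cref{cor:Potts,cor:kspin}}{Corollaries 1 and 2}}
\label{proof:corollaries}
For $k=2$, the diluted model places an independent Poisson number of edges with mean $t/n$ on each pair of distinct vertices, and it has $t/2$ loops on average. It can thus be coupled with $G(n,t/n)$ so that the two differ in $O(1)$ edges in expectation. Replacing the Haar measure by the counting measure adds $\log|\Gamma|$ to both the free energy and the Bethe functional.

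For the Potts model, write $\rho_x=x\delta_0+(1-x)\mathrm{Unif}(\mathbb Z_q)$. Considering a single spin in a field shows that $\rho_x\in\cM$ and that $\rho_x\preceq\rho_{x'}$ for $0\leq x\leq x'\leq1$. The field $\ell$ generated by $\rho_x$ equals $1+(e^\beta-1)\rho_x(\{\sigma\})$. Up to the factor $1+(e^\beta-1)/q$, its values are $1+(q-1)\gamma x$ at $\sigma=0$ and $1-\gamma x$ elsewhere, and $\rho_y(\ell)$ equals $1+(q-1)\gamma xy$. On states carried by $\{\rho_x:x\in[0,1]\}$, the map $T_{t,0}$ is therefore \eqref{eq:PottsBP}, and $\cB_{t,0}+\log q=\cB^{\mathrm P}_{\beta,b}$. By \cref{thm:main}, the limiting free energy is at least $\varphi(\beta,b)$.

Conversely, each marginal of a pinned Potts model is invariant under permutations of the nonzero colors and has nonnegative Fourier coefficients. It thus equals $\rho_x$ for some $x\in[0,1]$. The fixed point in \cref{prop:cavity} is carried by these messages, so the limit is at most $\varphi(\beta,b)$.

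For the multi-spin model, $\cM$ consists of the laws on $\{\pm1\}$ with mean in $[0,1]$. Messages with means $x_2,\dots,x_k$ generate the field $\cosh(\beta)(1+\sigma\tanh(\beta)x_2\cdots x_k)$. Substituting this into \cref{thm:main} gives \cref{cor:kspin}.
\qed

\subsection{Proof of \texorpdfstring{\cref{thm:firstOrder}}{Theorem 2}}
\label{proof:thm:firstOrder}
We use the following moment estimates, which are proved in \cref{proof:lem:moments}. Constants denoted by $C$ depend only on $q$ and $t$.

\begin{lemma}
\label{lem:moments}
Let $q\geq3$, $t>1$, and $t\gamma\leq1$. Let $\pi\in\cP([0,1])$ have mean $m\geq x_b$ and second moment $\varsigma$, and let $m'$ and $\varsigma'$ be the moments of its image under \eqref{eq:PottsBP}. Then:
\begin{enumerate}[leftmargin=*]
\item $m'\leq x_b+t\gamma m\min\{q+1,1+Cm\}$.
\item $\varsigma'\leq\gamma\varsigma+Cm^2$.
\item If $t\gamma=1$, then $m'\geq m+m^2/(2q)-Cm\varsigma$.
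\end{enumerate}
\end{lemma}

We use $\gamma\in[0,1)$ as the parameter in place of $\beta$ and set $f(\gamma)=\varphi(\beta,0)-\varphi_0(\beta)\geq0$. Let $\gamma_c=\inf\{\gamma:f(\gamma)>0\}$, which corresponds to $\beta_c$. The claimed bounds on $\beta_c$ read $0<\gamma_c<1/t$. As a limit of uniformly Lipschitz free energies, $\varphi$ is Lipschitz in $(\beta,b)$.

\smallskip
\emph{Step 1: $f(1/t)>0$.} Take $\gamma=1/t<1$ and a small $b>0$. Let $\pi_0=\delta_0,\pi_1=\delta_{x_b},\pi_2,\dots$ be the iterates of \eqref{eq:PottsBP}. They are stochastically increasing, so their means $m_j$ are nondecreasing and $m_j\geq x_b$ for $j\geq1$. The second moments satisfy $\varsigma_1=m_1^2$. Since $\gamma<1$, \cref{lem:moments} (2) and induction give $\varsigma_j\leq Cm_j^2$ for all $j\geq1$.

By items (1) and (3), there is $m_\ast>0$, independent of $b$, such that for $j\geq1$,
\[
m_{j+1}\leq(q+2)m_j,\qquad\text{and}\qquad m_{j+1}\geq m_j+\frac{m_j^2}{4q}\quad\text{if }m_j\leq m_\ast .
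\]
Suppose that $x_b\leq m_\ast$. Then there is a last index $j\geq1$ with $m_j\leq m_\ast$, and it satisfies $m_j\geq m_\ast/(q+2)$. For this $j$, the increment $m_{j+1}-m_j$ is at least a constant $\delta>0$ which does not depend on $b$.

The mixed second derivative of $\log(1+(q-1)\gamma xy)$ is at least $(q-1)\gamma/q^2$ on $[0,1]^2$. By \eqref{eq:gain} and a monotone coupling of $\pi_j$ and $\pi_{j+1}$,
\[
\begin{aligned}
\cB^{\mathrm P}_{\beta,b}(\pi_{j+1})-\cB^{\mathrm P}_{\beta,b}(\pi_j)&\geq\frac t2\iint\log\big(1+(q-1)\gamma xy\big)\,d(\pi_{j+1}-\pi_j)^{\otimes2}(x,y)\\
&\geq\frac{(q-1)\delta^2}{2q^2}.
\end{aligned}
\]
By \cref{prop:improvement}, the Bethe values of the iterates are nondecreasing and bounded by $\varphi(\beta,b)$. Also $\cB^{\mathrm P}_{\beta,b}(\pi_0)\geq\varphi_0(\beta)$. Hence $\varphi(\beta,b)\geq\varphi_0(\beta)+(q-1)\delta^2/(2q^2)$, and we let $b\downarrow0$.

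\smallskip
\emph{Step 2: location of the transition.} By Step 1 and continuity, $\gamma_c<1/t$. From now on $b=0$. If $t\gamma\leq1$, \cref{lem:moments} (1) shows that a fixed point with mean $m>0$ must satisfy
\begin{equation}
\label{eq:isolated}
(q+1)t\gamma\geq1\qquad\text{and}\qquad m\geq(1-t\gamma)/C .
\end{equation}
The first inequality gives $\gamma_c>0$. By the definition of $\gamma_c$ and continuity, $f=0$ on $[0,\gamma_c]$.

\smallskip
\emph{Step 3: nondifferentiability.} Choose $\gamma_l\downarrow\gamma_c$ with $f(\gamma_l)>0$, and a maximizing fixed point at each $\gamma_l$. These fixed points have positive mean. By compactness, continuity, and \eqref{eq:isolated}, a subsequence converges to a fixed point $\pi$ at $\gamma_c$ which has mean $m>0$ and Bethe value $\varphi_0(\beta_c)$.

For $\gamma>\gamma_c$, the image of $\pi$ under \eqref{eq:PottsBP} stochastically dominates $\pi$. By \cref{prop:improvement},
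\[
f(\gamma)\geq g(\gamma)\coloneqq\cB^{\mathrm P}_{\beta,0}(\pi)-\varphi_0(\beta),\qquad\text{and}\qquad g(\gamma_c)=0 .
\]
To differentiate $g$, consider the last term of $\cB^{\mathrm P}_{\beta,0}$. For each $i\leq D$, the argument of the logarithm equals the same expression with the $i$-th factors omitted, multiplied by $1+(q-1)\gamma x_i\bigoplus_{i'\neq i}\gamma x_{i'}$. Apply the chain rule and the identity $\EE[D\Phi(D-1)]=t\,\EE[\Phi(D)]$, and use that $\pi$ is a fixed point at $\gamma_c$. This yields
\[
g'(\gamma_c)=\Big(t-\frac t2\Big)\EE\frac{(q-1)x_1x_2}{1+(q-1)\gamma_cx_1x_2}\geq\frac{t(q-1)m^2}{2q}>0 .
\]
So $f$ vanishes to the left of $\gamma_c$ and grows at least linearly to its right. As $\varphi_0$ is smooth and $d\gamma/d\beta>0$, the function $\varphi(\cdot,0)$ is not differentiable at $\beta_c$.
\qed

\section{Concluding Remarks}

We have proved the Bethe formula for ferromagnets of Ginibre type on Erd\H{o}s--R\'enyi graphs and hypergraphs, and deduced that the Potts transition on these graphs is of first order for $q\geq3$. The min--max form \eqref{eq:linearization} is what allows us to compare the Gibbs measure with an arbitrary fixed point. The two states need not be ordered with respect to each other, because the linear term $r(u,v)$ is exact for both of them.

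Some related questions are not settled here. The prediction of \cite{DMS} concerns all locally tree-like graph sequences, whereas our proof uses the independence of the edges. Random graphs with a prescribed degree distribution are the natural next case. The argument also depends on Ginibre's inequalities, so it does not cover the Heisenberg model or external fields of both signs. Finally, we obtain no rate of convergence for the free energy, since \cref{prop:RS} is proved by compactness.

\appendix

\section{Proofs of Auxiliary Results}

\subsection{Proof of \texorpdfstring{\cref{lem:gluing}}{Lemma 1}}
\label{proof:lem:gluing}
Fields depend continuously on the messages which generate them, $\BP$ is continuous, and the relation $\preceq$ on $\cM$ is closed. We may therefore assume that every ordered pair of messages is exactly of the form $(\mu_{H,o},\mu_{H+f,o})$ and that every other message is of the form $\mu_{H,o}$. The inequalities for $\mu(\chi)$ then follow from \cref{prop:Ginibre} and \eqref{eq:supermodular}.

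Let $\mu$ and $\mu'$ come from $H_1$ and $H_1+f$. For $2\leq j\leq k$, let the $j$-th messages generating $\ell$ and $\ell'$ come from $H_j$ and $H_j+f_j$. Place these $k$ systems on disjoint sets of spins, let $J$ act on their roots, and put $H=\sum_{j=1}^kH_j$ and $g=\sum_{j=2}^kf_j$. Then
\[
\begin{aligned}
\mu(\ell)&=\frac{Z(H+J)}{Z(H)},&\qquad\mu'(\ell)&=\frac{Z(H+J+f)}{Z(H+f)},\\
\mu(\ell')&=\frac{Z(H+J+g)}{Z(H+g)},&\mu'(\ell')&=\frac{Z(H+J+f+g)}{Z(H+f+g)} .
\end{aligned}
\]
By Jensen's inequality, $\mu(\ell)\geq e^{\langle J\rangle_H}\geq1$, and clearly $\mu'(\ell)\leq e^K$. Applying \eqref{eq:supermodular} to the increments $f$ and $J$ gives $\mu(\ell)\leq\mu'(\ell)$. This proves (1).

The $k$ systems are disjoint, so $Z(H+f+g)Z(H)=Z(H+f)Z(H+g)$. Item (2) is thus \eqref{eq:supermodular} for the Hamiltonian $H+J$.

For (3), take a new root with external field $B$. For each $j\leq d'$, take disjoint copies of the systems which generate $\ell_j'$. In the first Hamiltonian, use the smaller Hamiltonians for the systems with $j\leq d$, and join only these systems to the root through their interactions. In the second, use the larger Hamiltonians and join all of the systems. The difference is ferromagnetic, and the two root marginals are $\BP(\ell_1,\dots,\ell_d)$ and $\BP(\ell_1',\dots,\ell_{d'}')$.
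\qed

\subsection{Proof of \texorpdfstring{\cref{lem:pinning}}{Lemma 2}}
\label{proof:lem:pinning}
We approximate the system by ones which have only a ferromagnetic Hamiltonian. Replace each field $\ell_{J,\mu_2,\dots,\mu_k}$ at a vertex $i$ by the term $J(\sigma_i,\sigma_{o_2},\dots,\sigma_{o_k})$, where $o_2,\dots,o_k$ are the roots of new disjoint systems whose root marginals approximate $\mu_2,\dots,\mu_k$. Integrating out the new spins produces, up to a constant factor, a weight which converges uniformly to the given field.

Next, let $\iota$ be the sum of the real parts of the standard characters of the factors of $\Gamma$. It is ferromagnetic and has a unique maximum at $0$, so the normalization of $e^{\lambda\iota}d\sigma$ tends to $\delta_0$ as $\lambda\to\infty$. Replace each pin at a vertex $i$ by the term $\lambda\iota(\sigma_i)$. All other weights are continuous and positive. The law of the original spins in the approximating systems therefore converges weakly to the given Gibbs measure, and (1) passes to the limit.

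For (2), approximate the two systems on the same set of spins, using the same approximations for the fields. The two Hamiltonians differ by a ferromagnetic function, so $\mu_i\preceq\mu_i'$.

For (3), first add the new vertices as isolated spins, which leaves $\mu_i$ unchanged. By (2), $\mu_i\preceq\mu_i'$. Now pin $R$ in the enlarged system. The added terms then involve no unpinned vertex of the original system, so the marginal at $i$ becomes $\mu_i^R$. By (2), $\mu_i'\preceq\mu_i^R$. Two applications of \eqref{eq:metric} give $\sd(\mu_i,\mu_i')=\sa(\mu_i')-\sa(\mu_i)\leq\sa(\mu_i^R)-\sa(\mu_i)$.
\qed

\subsection{Proof of \texorpdfstring{\cref{lem:moments}}{Lemma 3}}
\label{proof:lem:moments}
For $x,y\in[0,1]$,
\[
x\oplus y-x-y=\frac{(q-2)xy-(q-1)xy(x+y)}{1+(q-1)xy}.
\]
Since $q\geq3$, this gives
\begin{equation}
\label{eq:oplusBounds}
\frac{xy}q-qxy(x+y)\leq x\oplus y-x-y\leq qxy,\qquad(x\oplus y)^2\leq x^2+y^2+Cxy .
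\end{equation}
For $s\in[0,t]$, let $\zeta_s=x_b\oplus\gamma x_1\oplus\cdots\oplus\gamma x_{D_s}$, where $D_s$ is Poisson with mean $s$. Then $\zeta_0=x_b$, and $\zeta_t$ has moments $m'$ and $\varsigma'$. By \eqref{eq:Poisson}, for bounded $\phi$ and an independent $x\sim\pi$,
\[
\frac d{ds}\EE\phi(\zeta_s)=\EE\big[\phi(\zeta_s\oplus\gamma x)-\phi(\zeta_s)\big].
\]

By \eqref{eq:oplusBounds}, $\frac d{ds}\EE\zeta_s\leq\gamma m(1+q\EE\zeta_s)$. Using $\EE\zeta_s\leq1$, we get $\EE\zeta_s\leq x_b+(q+1)t\gamma m\leq(q+2)m$. Inserting this bound into the same differential inequality gives $m'\leq x_b+t\gamma m(1+Cm)$. This proves (1).

Similarly, $\frac d{ds}\EE\zeta_s^2\leq\gamma^2\varsigma+Cm^2$. As $x_b\leq m$ and $t\gamma\leq1$, we obtain $\EE\zeta_s^2\leq\gamma\varsigma+Cm^2$ for all $s\leq t$. This proves (2).

Finally, the lower bound in \eqref{eq:oplusBounds}, the two estimates above, and $m^2\leq\varsigma$ give
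\[
\frac d{ds}\EE\zeta_s\geq\gamma m+\frac{\gamma m}q\EE\zeta_s-Cm\varsigma .
\]
In particular, $\EE\zeta_s\geq s\gamma m-Cm\varsigma$. Inserting this and integrating over $[0,t]$ with $t\gamma=1$ proves (3).
\qed

\end{document}
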